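# On Razmyslov's and Weyl's bound in small characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that the invariants of any number of $n\times n$ matrices are generated in degree less than $2n^2$ whenever the characteristic $p$ exceeds $n$, and in degree at most $n^2$ if $p\ge 2n-1$. Likewise, the Nagata–Higman theorem holds with a quadratic bound whenever $n!$ is invertible. Both the range of characteristics and the order of growth are optimal. We then prove Weyl's degree bound on vector invariants for linearly reductive groups in every characteristic. Hence the regular representation of a finite group attains the Noether number whenever the group order is invertible.

## 1. Introduction

Let $V$ be an $\ell$-dimensional representation of a group $G$ over a field $k$. For a graded algebra $A$, write $\beta(A)$ for the least $d$ such that $A$ is generated in degrees $\le d$. In characteristic zero, Weyl [We] obtained the invariants of any number of vectors from those of $\ell$ vectors by polarization. This gives *Weyl's bound*
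$$\beta(k[V^m]^G)\le\beta(k[V^\ell]^G)\qquad\text{for all }m. \tag{1.1}$$
In characteristic $p>0$ the left side can be unbounded. Knop [Kn], for finite groups, and Derksen and Makam [DM], for connected reductive groups, recovered Weyl's theorem when $p$ is large compared with the degrees of the generators. This paper concerns smaller characteristics.

The basic example is $GL(n)$ acting by conjugation on $m$-tuples of $n\times n$ matrices. By Procesi [Pr] and Razmyslov [Ra1], its degree problem is tied to the theorem of Dubnov–Ivanov, Nagata and Higman: in characteristic $0$ or $p>n$, an algebra with the identity $x^n=0$ is nilpotent. Higman [Hi] bounded the index of nilpotence by $2^n-1$. In characteristic zero, Razmyslov lowered this to $n^2$, and Kuzmin [Ku] gave the lower bound $n(n+1)/2$. For $p\le n$ there is no bound independent of the number of generators, either for nil algebras or for matrix invariants [DKZ].

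Razmyslov's proof survives for $p>n^2+1$, and Derksen and Makam [DM, §1.1] ask what happens for $n<p\le n^2+1$. For $p$ close to $n$, the bounds known to us are either exponential in $n$ (see [Lo]) or grow with the number $m$ of generators, like Domokos's bound of order $mn^4$ [Do]. Our main result (Theorems 4.1 and 4.3) is that
$$N(n,p):=n\cdot\max(n,\;3n-p-1) \tag{1.2}$$
is a bound in both problems for every $p>n$. This number equals $n^2$ for $p\ge 2n-1$, and it is at most $2n(n-1)$ for $n\ge2$. It follows that Weyl's polarization theorem holds for matrix invariants if $p\ge 2n-1$. For $n<p<2n-1$ we obtain it with $N(n,p)$ matrices in place of $n^2$.

We start from Razmyslov's observation that the sign character exchanges symmetrizers and antisymmetrizers but acts on long cycles by a scalar. He then appeals to the semisimplicity of the group algebra. We use an elementary descent instead (section 3), which can halt only at a pair $(r,s)$ with $r+s=p$. At such a pair the obstruction behaves like the invariant theory of a finite group, and section 2 proves a Noether bound for it. That proof is modeled on the inclusion–exclusion argument of Fogarty [Fo] and Benson, as used in [Kn, Theorem 2.1]. A product of Capelli determinants takes the place of the sum over the group.

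Section 5, which is independent of the others, treats linearly reductive groups. For them, polarization fails in positive characteristic, even for tori [Gr]. We show that (1.1) holds nevertheless, because arbitrary multilinear lifts of the generators can be used in place of their polarizations. In particular, the regular representation of a finite group $G$ attains the Noether number whenever $|G|\in k^\times$. This was known in characteristic zero (Schmid [Sch]), for $p>|G|$ (Smith [Sm]) and for $p\ge\frac38|G|+1$ (Knop [Kn, Corollary 7.5]). Multilinear invariants in positive characteristic have also been studied by Ganapathy [Ga].

## 2. A Noether bound modulo a symmetrizer

For a finite set $I$ let $S_I$ be its symmetric group, and put
$$a_I:=\sum_{\pi\in S_I}\operatorname{sgn}(\pi)\,\pi,\qquad h_I:=\sum_{\pi\in S_I}\pi .$$
If $I=\{1,\dots,t\}$ we write $S_t$, $a_t$, $h_t$. For $x\in kS_t$ and $y\in kS_u$, let $x\otimes y\in kS_{t+u}$ be their product on disjoint sets of letters. With $d$ fixed, $\langle x\rangle$ denotes the two-sided ideal of $kS_d$ generated by $x\in kS_t$. We set $\langle x\rangle=0$ if $t>d$.

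In this section $k$ is algebraically closed of characteristic $p>0$, and $r,s\ge1$ satisfy $r+s=p$. Put $G=GL(r)$ and $U=k^r$. Weights of $G$ are $r$-tuples of integers, and a dominant weight $\lambda$ is called *small* if $\lambda_1-\lambda_r\le s$. We use four standard facts.

**(a)** The homomorphism $\rho:kS_d\to\operatorname{End}_G(U^{\otimes d})$ is surjective with kernel $\langle a_{r+1}\rangle$ ([DP, §4]).

**(b)** The class of tilting modules contains $U$ and $U^*$ and is closed under direct sums, direct summands and tensor products. The indecomposable ones are the modules $T(\lambda)$, indexed by their highest weights. If $\lambda$ is a maximal weight of a tilting module, then $T(\lambda)$ is a summand of it. If $\lambda$ is small, then $T(\lambda)$ is simple ([Ja, II.E]).

**(c)** Call a tilting module *negligible* if it has no summand $T(\lambda)$ with $\lambda$ small. The tensor product of a negligible module with any tilting module is negligible ([GM], [Ja, II.E]).

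**(d)** For $b\in\mathbb Z$, the Capelli determinant
$$C(b)=\sum_{\pi\in S_r}\operatorname{sgn}(\pi)\prod_{i=1}^r\bigl(E_{\pi(i),i}+(r-i-b)\,\delta_{\pi(i),i}\bigr)$$
is a $G$-invariant element of degree $r$ in the enveloping algebra of $\mathfrak{gl}_r$. Here the factors are ordered by increasing $i$. It acts on the simple module of highest weight $\lambda$ by the scalar $\prod_i(\lambda_i+r-i-b)$. (See [HU]. The element and its invariance are defined over $\mathbb Z$.)

The quotient of $kS_d$ by $\langle a_{r+1}\rangle+\langle h_{s+1}\rangle$ is familiar from Razmyslov's work on trace identities [Ra2] and from the completely splittable modules of Kleshchev [Kl] and Mathieu [Ma]. The following lemma belongs to that circle of ideas, and we include a proof.

**2.1. Lemma.** *A $G$-endomorphism of $U^{\otimes d}$ which factors through a negligible module lies in $\rho\langle h_{s+1}\rangle$.*

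*Proof:* Write $U^{\otimes d}=X\oplus Y$, where $X$ is a sum of modules $T(\lambda)$ with $\lambda$ small and $Y$ is negligible. Let $\varepsilon$ be the projection onto $Y$. Suppose $f$ factors through a negligible module $Z$. Then $(1-\varepsilon)f(1-\varepsilon)=0$, since a non-zero composite $T(\lambda)\to Z\to T(\mu)$ between simple modules would split $T(\lambda)$ off $Z$. So $f$ lies in the ideal generated by $\varepsilon$. It therefore suffices to treat the projection onto an indecomposable summand $T(\lambda)$ of $Y$.

Here $\lambda$ is a partition of $d$ with $\lambda_1-\lambda_r\ge s+1$. Thus its diagram has at least $s+1$ columns of height less than $r$. Let $\mu$ be the diagram formed by $s+1$ such columns, and let $b_1,\dots,b_q$ be the heights of the other columns of $\lambda$. Every hook of $\mu$ has length at most $(s+1)+(r-1)-1<p$.

Let $c$ be a Young symmetrizer of shape $\mu$, with the row symmetrizer acting first. Then $c^2=Hc$, where $H$ is the product of the hook lengths, and $H\ne0$ in $k$. As all $b_i\le r<p$, the element
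$$y:=c\otimes a_{b_1}\otimes\dots\otimes a_{b_q}$$
is a non-zero multiple of an idempotent. It lies in $\langle h_{s+1}\rangle$ because $\mu_1=s+1$.

The image of $\rho(y)$ is a summand of $U^{\otimes d}$, hence tilting. It is contained in the tensor product of the exterior powers given by the columns of $\lambda$, so all its weights are $\le\lambda$. The weight $\lambda$ occurs. To see this, apply $y$ to the tensor which has the $i$-th basis vector in every box of row $i$, and note that $\prod\mu_i!\neq0$ in $k$. By (b), $T(\lambda)$ is a summand of the image. Hence the projection onto our copy of $T(\lambda)$ factors through $\rho(y)$, and by (a) it lies in $\rho\langle y\rangle$. ∎

**2.2. Theorem.** *Let $K\subseteq\{1,\dots,d\}$ with $|K|>r(s-1)$. Modulo $\langle a_{r+1}\rangle+\langle h_{s+1}\rangle$, the space $kS_d$ is spanned by the permutations which stabilize some non-empty subset of $K$.*

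*Proof:* Put $V=\operatorname{End}(U)$ and identify $\operatorname{End}(U^{\otimes d})$ with $V^{\otimes d}$. For $T\subseteq\{1,\dots,d\}$ with complement $T'$ we have $V^{\otimes d}=V^{\otimes T}\otimes V^{\otimes T'}$. By (a),
$$(V^{\otimes T})^G\otimes(V^{\otimes T'})^G=\rho\bigl(k[S_T\times S_{T'}]\bigr). \tag{2.1}$$

Consider the element
$$z:=\prod_{b=r}^{p-2}C(b),$$
where $z=1$ if $s=1$. It has degree $r(s-1)$. It acts on the trivial module by a scalar $z_0$, which is a product of integers $r-i-b$ with $-p<r-i-b<0$. So $z_0\ne0$.

Next let $\lambda\neq0$ be small with $\sum\lambda_i=0$. Then $\lambda_1\ge1$ and $\lambda_r\le-1$, so $r\le\lambda_1+r-1\le p-2$. By (d), $z$ annihilates $T(\lambda)$.

For $T\subseteq K$, let $z_T$ be the operator on $V^{\otimes d}$ which is $z$ on $V^{\otimes T}$ and the identity on $V^{\otimes T'}$. It commutes with $G$, and $z_\emptyset=z_0$. We claim that
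$$\sum_{T\subseteq K}(-1)^{|T|}z_T=0. \tag{2.2}$$
Indeed, $z$ is a linear combination of products $\xi_1\cdots\xi_q$ with $\xi_i\in\mathfrak{gl}_r$ and $q<|K|$. Such a product acts on $V^{\otimes T}$ as
$$\sum_{j_1,\dots,j_q\in T}\xi_1^{(j_1)}\cdots\xi_q^{(j_q)},$$
where the superscript indicates the tensor factor. In (2.2), a given term receives the coefficient $\sum(-1)^{|T|}$, summed over $\{j_1,\dots,j_q\}\subseteq T\subseteq K$. This vanishes because $\{j_1,\dots,j_q\}\ne K$.

Now let $f\in(V^{\otimes d})^G$. By (2.2), $f$ is a linear combination of the $z_Tf$ with $\emptyset\neq T\subseteq K$. For such a $T$, decompose the tilting module $V^{\otimes T}$ as $M_0\oplus M_1\oplus M_2$. Here $M_0$ is trivial, $M_1$ is a sum of modules $T(\lambda)$ with $\lambda\ne0$ small, and $M_2$ is negligible. All weights of $V^{\otimes T}$ have sum zero, so $z$ annihilates $M_1$. It preserves $M_0$ and $M_2$. Hence
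$$z_Tf\in(M_0\otimes V^{\otimes T'})^G+Z^G,\qquad Z:=M_2\otimes V^{\otimes T'}.$$

The first summand is contained in (2.1), and so comes from permutations which stabilize $T$. An element $g\in Z^G$, regarded as an endomorphism of $U^{\otimes d}$, is the composite
$$U^{\otimes d}\to Z\otimes U^{\otimes d}\to U^{\otimes d},\qquad x\mapsto g\otimes x\mapsto g(x).$$
The middle term is negligible by (c), so $g\in\rho\langle h_{s+1}\rangle$ by Lemma 2.1. The theorem now follows from (a). ∎

Theorem 2.2 is a statement about spanning by integral vectors. It therefore holds over every field of characteristic $p$.

## 3. Long cycles

Now $k$ is any field. We let $p$ denote its characteristic if that is positive, and put $p=\infty$ otherwise. The next lemma is the homotopy formula of the Koszul complex, written in the group algebra.

**3.1. Lemma.** *Let $r,s\ge1$, and let $I,J$ be disjoint sets with $|I|=r$ and $|J|=s$. Then*
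$$(r+s)\,a_Ih_J=\sum_{j\in J}a_{I\cup\{j\}}h_J+\sum_{i\in I}h_{J\cup\{i\}}a_I .$$

*Proof:* Decomposition into cosets gives
$$a_{I\cup\{j\}}=\Bigl(1-\sum_{i\in I}(i\,j)\Bigr)a_I,\qquad h_{J\cup\{i\}}=\Bigl(1+\sum_{j\in J}(i\,j)\Bigr)h_J .$$
With $\theta=\sum_{i\in I,\,j\in J}(i\,j)$, the two sums in the lemma are $(s-\theta)a_Ih_J$ and $(r+\theta)a_Ih_J$. ∎

Let $\mathcal Z_d\subseteq kS_d$ be the span of the permutations which are not $d$-cycles.

**3.2. Theorem.** *Assume $p>n\ge1$ and $d>N(n,p)$. Then $kS_d=\mathcal Z_d+\langle a_{n+1}\rangle$.*

*Proof:* Put $\mathcal D:=\mathcal Z_d+\langle a_{n+1}\rangle$. This space is stable under conjugation, but it is not a priori an ideal. Let $\mathcal I$ be the largest two-sided ideal of $kS_d$ contained in $\mathcal D$. We assume $1\notin\mathcal I$ and derive a contradiction.

Let $\iota$ be the automorphism $\sigma\mapsto\operatorname{sgn}(\sigma)\sigma$ of $kS_d$. For every $x$ we have $\iota(x)\equiv(-1)^{d-1}x$ modulo $\mathcal Z_d$. Since $\iota\langle a_{n+1}\rangle=\langle h_{n+1}\rangle$, both of these ideals lie in $\mathcal I$.

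Call a triple $(e,r,s)$ *admissible* if $0\le r,s\le n$, if $e\in kS_t$ for some $t\le n(n-s)$, and if
$$\langle e\rangle\not\subseteq\mathcal I,\qquad\langle e\otimes a_{r+1}\rangle\subseteq\mathcal I,\qquad\langle e\otimes h_{s+1}\rangle\subseteq\mathcal I. \tag{3.1}$$
The triple $(1,n,n)$ is admissible, with $t=0$. Choose an admissible triple for which $r+s$ is minimal. As $t\le n^2<d$ and $a_1=h_1=1$, the conditions (3.1) force $r,s\ge1$.

*Step 1: $r+s=p$.* Suppose not. Since $0<r+s\le2n<2p$, the number $r+s$ is then invertible in $k$. By minimality $(e,r-1,s)$ is not admissible, so $e':=e\otimes a_r$ satisfies $\langle e'\rangle\not\subseteq\mathcal I$. It involves $t+r\le n(n-s+1)$ letters. We have
$$\langle e'\otimes a_{r+1}\rangle\subseteq\langle e\otimes a_{r+1}\rangle\subseteq\mathcal I,$$
and Lemma 3.1 gives
$$\langle e'\otimes h_s\rangle\subseteq\langle e\otimes a_{r+1}\rangle+\langle e\otimes h_{s+1}\rangle\subseteq\mathcal I.$$
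Thus $(e',r,s-1)$ is admissible, contrary to minimality.

In particular, the proof is complete if $p>2n$. Otherwise $s=p-r\ge p-n$, and therefore
$$2t+r(s-1)\le 2n(n-s)+n(s-1)=n(2n-s-1)\le n(3n-p-1)<d. \tag{3.2}$$

*Step 2: $\sigma e\in\mathcal D$ for every $\sigma\in S_d$.* Let $I=\{t+1,\dots,d\}$. The set $I\cap\sigma(I)$ has at least $d-2t$ elements. By (3.2) it contains a subset $K$ with $|K|=r(s-1)+1$. Note that $|K|\le rs\le n^2<d$.

Both $K$ and $\sigma^{-1}(K)$ lie in $I$. So there is $\gamma\in S_I$ with $\gamma(\sigma^{-1}x)=x$ for all $x\in K$. Then $\tau:=\sigma\gamma^{-1}$ fixes $K$ pointwise, and $\sigma e=\tau\gamma e$.

Apply Theorem 2.2 to $kS_I$ and write $\gamma=\gamma_1+\gamma_2$. Here $\gamma_1$ lies in the ideal of $kS_I$ generated by the antisymmetrizers on $r+1$ letters and the symmetrizers on $s+1$ letters. The element $\gamma_2$ is a linear combination of permutations of $I$, each of which stabilizes a non-empty subset of $K$.

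By (3.1) we have $\tau\gamma_1e\in\mathcal I$. Since $\tau$ and all elements of $S_t$ fix $K$ pointwise, every permutation occurring in $\tau\gamma_2e$ stabilizes a non-empty subset of $K$. As $|K|<d$, none of them is a $d$-cycle. Hence $\tau\gamma_2e\in\mathcal Z_d$, which proves Step 2.

Finally, $\sigma e\sigma'$ is conjugate to $\sigma'\sigma e$ for all $\sigma,\sigma'\in S_d$. So Step 2 gives $\langle e\rangle\subseteq\mathcal D$, and hence $\langle e\rangle\subseteq\mathcal I$. This contradicts (3.1). ∎

## 4. Matrix invariants and nil algebras

Let $k$ be infinite and let $M_n$ be the space of $n\times n$ matrices. By Donkin's theorem [Dn], the algebra $k[M_n^m]^{GL(n)}$ is generated by the coefficients of the characteristic polynomials of all words in the $m$ matrices. If $p>n$, Newton's formulas show that the traces of words suffice.

**4.1. Theorem.** *Assume $p>n$. For every $m$, the algebra $k[M_n^m]^{GL(n)}$ is generated by the traces of the words of length at most $N(n,p)$. In particular, it is generated in degree less than $2n^2$, and in degree at most $n^2$ if $p\ge2n-1$.*

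*Proof:* Let $d>N(n,p)$. For $x\in kS_d$ consider the invariant
$$\operatorname{tr}_x(X_1,\dots,X_d):=\operatorname{tr}\bigl(x\circ(X_1\otimes\dots\otimes X_d)\bigr),$$
where $S_d$ permutes the factors of $(k^n)^{\otimes d}$. It vanishes for $x\in\langle a_{n+1}\rangle$. If $x$ is a permutation, it is a product of traces of words, one for each cycle of $x$. By Theorem 3.2, $\operatorname{tr}(X_1\cdots X_d)$ is therefore a linear combination of products of traces of shorter words. After substituting for the $X_i$, the same holds for every word of length $d$. Induction on $d$ finishes the proof. ∎

**4.2. Corollary.** *Assume $p>n$ and $m\ge m_0\ge N(n,p)$. Let $S$ generate $k[M_n^{m_0}]^{GL(n)}$. Then the $GL(m)$-module spanned by $S$ generates $k[M_n^m]^{GL(n)}$. For $p\ge2n-1$ one may take $m_0=n^2=\dim M_n$, as in Weyl's theorem.*

*Proof:* The algebra generated by this module contains all invariants of the first $m_0$ matrices and is stable under permuting the $m$ matrices. A word of length at most $N(n,p)$ involves at most $m_0$ of them. Now apply Theorem 4.1. ∎

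The passage to nil algebras is that of Procesi and Razmyslov. We spell it out, since it involves no denominators.

**4.3. Theorem.** *Let $A$ be an associative algebra without unit over a commutative ring $R$. Assume that $n\ge2$, that $n!\in R^\times$, and that $x^n=0$ for all $x\in A$. Then every product of $2n(n-1)$ elements of $A$ is zero. If $R$ is a field of characteristic $p$, then every product of $N(n,p)$ elements is zero.*

*Proof:* Let $d=N(n,p)+1$ if $R$ is a field, and $d=2n(n-1)+1$ otherwise. Then
$$RS_d=\mathcal Z_d+\langle a_{n+1}\rangle. \tag{4.1}$$
For a field this is Theorem 3.2. In general, consider the finitely generated abelian group $Q=\mathbb ZS_d/(\mathcal Z_d+\langle a_{n+1}\rangle)$. Theorem 3.2 gives $Q/pQ=0$ for every prime $p>n$. So $Q$ is finite, and its order divides a power of $n!$. Hence $Q\otimes R=0$.

For $y_1,\dots,y_n\in A$, inclusion–exclusion gives
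$$\sum_{\pi\in S_n}y_{\pi(1)}\cdots y_{\pi(n)}=\sum_{T\subseteq\{1,\dots,n\}}(-1)^{n-|T|}\Bigl(\sum_{i\in T}y_i\Bigr)^n=0. \tag{4.2}$$
Fix $x_1,\dots,x_{d-1}\in A$. Define a linear map $w:RS_d\to A$ which vanishes on $\mathcal Z_d$ and sends the cycle $(d\;i_1\cdots i_{d-1})$ to $x_{i_1}\cdots x_{i_{d-1}}$. By (4.1), it suffices to show that $w$ vanishes on $\langle a_{n+1}\rangle$.

That ideal is spanned by the elements $\sigma a_K$ with $\sigma\in S_d$ and $|K|=n+1$. If some cycle of $\sigma$ misses $K$, then $\sigma a_K\in\mathcal Z_d$. Otherwise, cut the cycles of $\sigma$ after each element of $K$. This produces $n+1$ non-empty strings. The $d$-cycles among the $\sigma\pi$, $\pi\in S_K$, correspond bijectively to the cyclic arrangements of these strings, and $\operatorname{sgn}(\pi)$ is the same for all of them.

Let $u'$ and $u''$ be the products of the $x_i$ before and after the letter $d$ in its string; either may be empty. Let $y_1,\dots,y_n$ be the products along the other strings. Then
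$$w(\sigma a_K)=\pm\,u''\Bigl(\sum_{\pi\in S_n}y_{\pi(1)}\cdots y_{\pi(n)}\Bigr)u'=0$$
by (4.2). ∎

**Remarks:** 1. The order of growth is optimal for every $p>n$. By Kuzmin's theorem [Ku], the group $Q$ has positive rank for $d=n(n+1)/2$. So it does not vanish modulo any prime, and Kuzmin's lower bound persists in both problems.

2. For $p\le n$ neither theorem holds with any bound independent of the number of generators. For matrix invariants this is [DKZ]. For nil algebras, take the maximal ideal of $k[x_1,\dots,x_m]/(x_1^p,\dots,x_m^p)$.

3. We do not know whether $N(n,p)$ can be replaced by $n^2$ when $n<p<2n-1$. Our method does not address the corresponding question of [DM] for matrix semi-invariants.

## 5. Weyl's bound for linearly reductive groups

Let $k$ be an infinite field of any characteristic. For an $S_d$-module $M$ and $m\ge0$, consider the space of coinvariants
$$M(m):=\bigl(M\otimes(k^m)^{\otimes d}\bigr)_{S_d}.$$
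The functor $M\mapsto M(m)$ is additive and right exact.

**5.1. Lemma.** *Let $M$ be a quotient of a finite direct sum of copies of the $S_d$-module $X=(k^\ell)^{\otimes d}$. If $M(\ell)=0$, then $M=0$.*

*Proof:* Otherwise $M$ has a simple quotient $D$, and $\operatorname{Hom}_{S_d}(X,D)\ne0$. Over any field, the simple $S_d$-modules are self-dual [Jm, Theorem 11.5]. Hence
$$D(\ell)^*=\operatorname{Hom}_{S_d}(X,D^*)\ne0 .$$
But $D(\ell)$ is a quotient of $M(\ell)=0$. ∎

Now let $G$ be a linearly reductive group, for instance a torus or a finite group with $|G|\in k^\times$. Let $U$ and $V$ be finite dimensional representations, and put $\ell=\dim V$.

Let $f(u,v_1,\dots,v_\ell)$ be an invariant on $U\oplus V^\ell$ which is homogeneous in each argument. Suppose it has degree $e$ in $u$ and total degree $d$ in the $v_i$. A *multilinear lift* of $f$ is an invariant $F$ on $U\oplus V^d$, of degree $e$ in $u$ and linear in each other argument, such that
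$$f=F(u,v_{i_1},\dots,v_{i_d})$$
for suitable indices $i_1,\dots,i_d$.

**5.2. Theorem.** *Every such $f$ has a multilinear lift. Take a multihomogeneous generating set of $k[U\oplus V^\ell]^G$, and choose any multilinear lift $F$ of each of its members. Then, for every $m$, the invariants*
$$F(u,v_{i_1},\dots,v_{i_d}),\qquad 1\le i_1,\dots,i_d\le m, \tag{5.1}$$
*generate $k[U\oplus V^m]^G$.*

*Proof:* Fix a bidegree $(e,d)$ and put $P:=k[U]_e\otimes(V^*)^{\otimes d}$. This is the space of polynomials on $U\oplus V^d$ which have degree $e$ in $u$ and are linear in each other argument. Substitution of variables identifies $P(m)$ with
$$k[U]_e\otimes S^d(V^*\otimes k^m)=k[U\oplus V^m]_{e,d}.$$

By linear reductivity, $P=P^G\oplus P'$, where $P'$ is the sum of the non-trivial simple $G$-submodules. Both summands are $S_d$-stable, and $P'(m)$ has no non-zero $G$-invariants. Thus
$$k[U\oplus V^m]^G_{e,d}=P^G(m). \tag{5.2}$$
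Index sequences $(i_1,\dots,i_d)$ with the same multiplicities are conjugate under $S_d$. So (5.2) implies that lifts exist.

Let $C\subseteq P^G$ be spanned by the products of chosen lifts in which the variables $v_1,\dots,v_d$ are distributed among the factors in any way, each being used once. This is an $S_d$-submodule. The image of $C(m)\to P^G(m)$ is the part of bidegree $(e,d)$ of the algebra generated by the elements (5.1).

For $m=\ell$ this algebra contains the given generating set. So $(P^G/C)(\ell)=0$. On the other hand, $P^G/C$ is a quotient of $P=P^G\oplus P'$, and as an $S_d$-module $P$ is a direct sum of copies of $(k^\ell)^{\otimes d}$. Lemma 5.1 gives $C=P^G$. By (5.2), the assertion follows for every $m$. ∎

Lifting and substitution preserve degrees, so we obtain Weyl's bound.

**5.3. Corollary.** *If $G$ is linearly reductive, then*
$$\beta(k[U\oplus V^m]^G)\le\beta(k[U\oplus V^{\dim V}]^G)\qquad\text{for all }m.$$

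The Noether number $\beta_k(G)$ of a finite group is the supremum of $\beta(k[W]^G)$ over all finite dimensional representations $W$.

**5.4. Corollary.** *Let $G$ be a finite group with regular representation $R$, and let $k$ be any field with $|G|\in k^\times$. Then $\beta_k(G)=\beta(k[R]^G)$.*

*Proof:* Extension of scalars does not change $\beta(k[W]^G)$, so we may assume that $k$ is algebraically closed. Let $V_1,\dots,V_q$ be the simple $G$-modules. Then $R=\bigoplus V_i^{\dim V_i}$, and any $W$ has the form $\bigoplus V_i^{m_i}$. Apply Corollary 5.3 to $V=V_1,\dots,V_q$ in turn, each time taking for $U$ the sum of the other isotypic components. This gives $\beta(k[W]^G)\le\beta(k[R]^G)$. ∎

**Remark:** The lifts cannot be replaced by polarizations. Let a cyclic group of order $q>p$, with $p\nmid q$, act faithfully on a line. The $GL(q)$-translates of the generator $x_1^q$ do not span a space containing $x_1\cdots x_q$, because $q!=0$ in $k$. But $x_1\cdots x_q$ is a multilinear lift of $x_1^q$.
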